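\documentclass[12pt]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newcommand{\ii}{\mathrm i}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\abs}[1]{\lvert #1\rvert}

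\title[Partial regularity for semialgebraic equations]{Partial Regularity for Semialgebraic Uniformly Elliptic Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The partial regularity theorem of Armstrong--Silvestre--Smart requires a $C^1$ operator, and so does not apply to Isaacs equations. Chu showed that its conclusion is false for general Lipschitz operators. We study the problem for semialgebraic operators, a class which contains every Isaacs operator with finitely many controls. We assume neither convexity nor differentiability, and we allow smooth variable coefficients.

We prove that, for every $k$, a viscosity solution has a Taylor expansion of order $k$ outside a set of Hausdorff dimension at most $n-\varepsilon_k$. The singular set is always nowhere dense. It has dimension at most $n-\varepsilon$ away from the zeros of a nontrivial differential polynomial in the data. Thus, for generic data, partial regularity holds for all solutions. For finitely many constant coefficient operators $L_i$ with running costs $f_i$, the condition on the data is $L_if_j\ne L_jf_i$.

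Some condition on the data is necessary. In high dimensions we construct a single homogeneous semialgebraic operator $F$ for which $F(D^2u)=0$ has $C^{1,1}$ solutions with singular sets of positive measure.
\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge2$, and let $\Sym(n)$ be the space of symmetric $n\times n$ matrices. An operator $F:\Sym(n)\to\R$ is \emph{uniformly elliptic} if, for some constants $0<\lambda\le\Lambda$,
\begin{equation}\label{eq:UE}
 \lambda\tr N\le F(M+N)-F(M)\le\Lambda\tr N\quad\text{whenever }N\ge0.
\end{equation}
For a function $u$ in the unit ball $B_1\subset\R^n$, let $\Sing(u)$ be the set of points near which $u$ is not $C^2$. Let $\Sing_\infty(u)\supset\Sing(u)$ be the set of points near which $u$ is not $C^\infty$. Both sets are relatively closed.

Viscosity solutions of $F(D^2u)=0$ can have singular points. Examples are due to Nadirashvili--Vl\u{a}du\c{t} \cite{NV} in dimension twelve, to Nadirashvili--Tkachev--Vl\u{a}du\c{t} \cite{NTV} in dimension five, and to Kim \cite{Kim} in dimension four. The basic bound on the size of the singular set is the following.

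\begin{theorem}[\cite{ASS}]\label{thm:ASS}
If $F$ satisfies \eqref{eq:UE} and $DF$ is uniformly continuous, then every viscosity solution of $F(D^2u)=0$ satisfies $\dim_{\cH}\Sing(u)\le n-\varepsilon$, where $\varepsilon=\varepsilon(n,\lambda,\Lambda)>0$.
\end{theorem}

As its authors point out, this theorem does not apply to the Isaacs equations of stochastic differential games; see also \cite[\S4.5]{FR}. Chu \cite{Chu} proved that the hypothesis on $DF$ cannot simply be dropped: up to a countable set, every compact nowhere dense subset of $\R^5$ is a singular set. His operator depends on the prescribed set and is assembled from infinitely many pieces. The operators met in applications are given by finite formulas, and this leaves the following question.

\begin{question}\label{Q}
Does partial regularity hold for Isaacs equations with finitely many controls, or more generally for operators given by a finite formula?
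\end{question}

The known positive results restrict the behavior of $F$ at its corners. Cabr\'e--Caffarelli \cite{CabC} proved full regularity for the minimum of a convex and a concave operator. Guti\'errez--Huang \cite{GH} proved partial regularity when $F$ is tangent at every matrix to a convex or concave operator. Their application to finite control sets is to the case where all switching hyperplanes are parallel. Sobral--Teixeira \cite{ST} assume instead that all solutions of all tangent equations are twice differentiable. We make no assumption on the tangent equations, which may have singular solutions.

Recall that a set is \emph{semialgebraic} if it is a finite union of sets defined by finitely many polynomial equations and inequalities. A function is semialgebraic if its graph is.

\begin{definition}
Let $m\ge0$. A function $F:\Sym(n)\times\R^m\to\R$ is a \emph{tame operator} if it is semialgebraic, each $F(\cdot,a)$ satisfies \eqref{eq:UE} with the same constants, and
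\begin{equation}\label{eq:Lip}
 \abs{F(M,a)-F(M,b)}\le C(1+\norm M)\abs{a-b}.
\end{equation}
\end{definition}

We consider continuous viscosity solutions of
\begin{equation}\label{eq:main}
 F(D^2u,a(x))=f(x)\quad\text{in }B_1,\qquad a\in C^\infty(B_1;\R^m),\quad f\in C^\infty(B_1).
\end{equation}
Every Isaacs equation
\begin{equation}\label{eq:Isaacs}
 \min_\alpha\max_\beta\bigl\{\tr(A_{\alpha\beta}(x)D^2u)-f_{\alpha\beta}(x)\bigr\}=0
\end{equation}
with finitely many controls, smooth data, and $\lambda I\le A_{\alpha\beta}\le\Lambda I$ has this form. One takes $a=(A_{\alpha\beta},f_{\alpha\beta})$, and composes the matrix variables with the nearest point projection onto $\{\lambda I\le A\le\Lambda I\}$. Other tame operators are the positive linear combinations of the ordered eigenvalues and the rational operators of \cite{Kim}.

\subsection{Expansions of every order}
Solutions of uniformly elliptic equations are twice differentiable almost everywhere by Trudinger's theorem \cite{Tr}. For $F(D^2u)=0$ and $\alpha<1$, Chu \cite{Chu} obtained $C^{2,\alpha}$ expansions outside a set of dimension less than $n$. For tame operators there is no limit on the order. Write $\cP_k$ for the polynomials of degree at most $k$.

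\begin{theorem}\label{thm:exp}
Let $F$ be tame and let $k\ge2$. There is $\varepsilon_k>0$, depending only on $F$ and $k$, with the following property. For every solution $u$ of \eqref{eq:main} there is a set $\Sigma_k$ with
$$\dim_{\cH}\Sigma_k\le n-\varepsilon_k$$
such that, for each $x\in B_1\setminus\Sigma_k$, some $P_x\in\cP_k$ satisfies, as $y\to x$,
\begin{equation}\label{eq:exp}
 u(y)-P_x(y)=O(\abs{y-x}^{k+1/2}),\qquad
 F(D^2P_x(y),a(y))-f(y)=O(\abs{y-x}^{k-3/2}).
\end{equation}
\end{theorem}

\begin{remark}
Without tameness this fails for $k=3$, even when $F\in C^1$. Let $g(t)=c\sum_{j\ge0}2^{-13j/4}\cos(2^jt)$ with $c>0$ small. Then $u=x_1x_2x_3+g(x_1)$ solves the uniformly elliptic equation $\Delta u-g''(u_{23})=0$, and the Weierstrass function $g$ has pointwise H\"older exponent $13/4$ at every point.
\end{remark}

\subsection{Partial regularity}
Let $j_x(a,f)\in\cP_{3n}^{m+1}$ denote the Taylor polynomial of degree $3n$ of $(a,f)(x+\cdot)$ at the origin. Our main result is the following.

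\begin{theorem}\label{thm:main}
Let $F$ be tame. There are $\varepsilon\in(0,1]$ and a nonzero polynomial $\mathcal R$ on $\cP_{3n}^{m+1}$, depending only on $F$, for which the following hold. Define the \emph{resonant set} of the data by
$$\Res(a,f):=\{x\in B_1\mid \mathcal R(j_x(a,f))=0\}.$$
\begin{enumerate}[label=\textup{(\roman*)}]
\item For every solution $u$ of \eqref{eq:main}, the set $\Sing_\infty(u)$ is nowhere dense.
\item For every solution $u$ of \eqref{eq:main},
$$\dim_{\cH}\bigl(\Sing_\infty(u)\setminus\Res(a,f)\bigr)\le n-\varepsilon.$$
\item For any smooth $(a,f)$ and almost every $p\in\cP_{3n}^{m+1}$, the set $\Res((a,f)+p)$ has dimension at most $n-1$.
\end{enumerate}
\end{theorem}

Thus the conclusion of Theorem \ref{thm:ASS}, with $\varepsilon$ depending on $F$, holds for every tame operator and generic data. The genericity condition is local, and it does not involve the solution or its boundary values. For constant matrices in \eqref{eq:Isaacs} it is explicit. We write $i$ for a pair $(\alpha,\beta)$ and set $L_iu:=\tr(A_iD^2u)$.

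\begin{corollary}\label{cor:Isaacs}
Let $u$ solve \eqref{eq:Isaacs} with constant matrices $A_i$ and smooth $f_i$. Suppose that
\begin{equation}\label{eq:nonres}
 L_if_j\ne L_jf_i\quad\text{for all }i\ne j
\end{equation}
outside a set of dimension at most $n-1$. Then there is a relatively closed set of dimension at most $n-\varepsilon$ outside which $u$ is smooth and exactly one of the equations $L_iu=f_i$ holds. Here $\varepsilon>0$ depends only on the operator.
\end{corollary}

For instance, if the $A_i$ are distinct, then \eqref{eq:nonres} holds when all the $f_i$ equal one generic quadratic polynomial.

\subsection{A resonant counterexample}
The resonant set cannot be omitted from Theorem \ref{thm:main}.

\begin{theorem}\label{thm:example}
For some $n$ there is a semialgebraic, positively $1$-homogeneous, uniformly elliptic operator $F:\Sym(n)\to\R$ with the following property. For every compact nowhere dense set $K\subset(-1,1)$ there is a viscosity solution $u\in C^{1,1}(B_1)$ of $F(D^2u)=0$ with
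$$(K\times\R^{n-1})\cap B_1\subset\Sing(u).$$
In particular, $\Sing(u)$ can have positive Lebesgue measure.
\end{theorem}

Here, unlike in \cite{Chu}, one operator serves for all $K$. The price is a large dimension, which we have not tried to reduce. The proof produces a nonzero solution supported in a slab, so unique continuation fails for $F$; for $C^{1,1}$ operators it was proved in \cite{AS}. A positive measure singular set also occurs for a semialgebraic function of the eigenvalues; see Corollary \ref{cor:iso}.

One case of Question \ref{Q} is not settled here. For finitely many controls and resonant data, such as $f_i\equiv0$, we do not know whether $\Sing(u)$ has measure zero. Theorem \ref{thm:exp} and Theorem \ref{thm:main}(i) do apply to that case.

\medskip

Let us describe the proofs. We divide the domain of $F$ into finitely many manifolds on which $F$ is smooth. On the set where $(D^2u,a)$ lies in a given manifold, $u$ solves a smooth system which contains an elliptic equation. At a density point of this set, an improvement of flatness argument in the manner of Caffarelli and Savin \cite{CC,Sa} gives expansions of all orders. This yields an almost everywhere statement with no estimate.

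The estimate comes from compactness. Subtract from $u$ an arbitrary polynomial of high degree and rescale. The resulting operators form a semialgebraic family, so their limits are again semialgebraic, and the almost everywhere statement applies to each limit. It follows that, within a bounded number of dyadic steps, the error of polynomial approximation improves on nine tenths of the subcubes. A similar passage from qualitative regularity to a bounded range of scales is used in \cite{ST}, there at every point. Iterating on average gives Theorem \ref{thm:exp}.

For Theorem \ref{thm:main}, consider a point with an expansion of high order at which $(D^2u,a)$ lies on a manifold of positive codimension. The Taylor polynomial either leaves the manifold at finite order or solves an overdetermined system to high order. The first alternative occurs only on countably many hypersurfaces. The second forces a relation among the derivatives of the data.

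The slab solution in Theorem \ref{thm:example} oscillates faster and faster near the boundary of the slab, as in the linear examples of Pli\'s and Miller \cite{Pl,Mi}. For a nonlinear equation there is a new difficulty: the Hessian must determine the phase of each oscillation that is being switched off. We take the frequencies in $\mathbb Q(\sqrt5)$, so that two phases determine all the others by the Fibonacci recursion. This makes the set of Hessians fit inside a suitable semialgebraic set.

\medskip

Section \ref{sec:density} proves the expansions at density points. Sections \ref{sec:exp}, \ref{sec:main}, and \ref{sec:example} prove Theorems \ref{thm:exp}, \ref{thm:main}, and \ref{thm:example}, respectively. Throughout, $\norm\cdot$ is the Frobenius norm and $\lambda_1(M)$ is the largest eigenvalue of $M$.

\section{Expansions at density points}\label{sec:density}

Let $\cM^\pm(X)$ be the maximum and the minimum of $\tr(AX)$ over $\lambda I\le A\le\Lambda I$. Let $\mathcal S(C)$ be the class of continuous $w$ with $\cM^+(D^2w)\ge-C$ and $\cM^-(D^2w)\le C$ in the viscosity sense. Suppose that $H(x,M)$ is continuous and satisfies \eqref{eq:UE} in $M$. If $H(x,D^2v)=0$, and $q$ is smooth with $\abs{H(x,D^2q)}\le C$, then $v-q\in\mathcal S(C)$.

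We use three standard facts. Bounded subsets of $\mathcal S(C)$ are locally equicontinuous \cite[Proposition 4.10]{CC}. They satisfy the Alexandrov--Bakelman--Pucci (ABP) estimate \cite[Theorem 3.2]{CC}. Functions in $\mathcal S(C)$ are twice differentiable almost everywhere, in the sense of having a second order Taylor expansion \cite{Tr}, \cite[\S3]{CCKS}. At such points the viscosity inequalities hold for the pointwise Hessian.

\begin{lemma}\label{lem:stab}
Let $w_j\in\mathcal S(C)$ converge to $w$ locally uniformly in $B_1$. Let $A$ be a positive definite matrix and $p$ a polynomial. Suppose that, for all $R,\eta>0$,
$$\bigl|\{x\in B_1\mid \norm{D^2w_j}\le R,\ \abs{\tr(AD^2w_j)-p}>\eta\}\bigr|\to0.$$
Then $w$ is smooth and $\tr(AD^2w)=p$.
\end{lemma}

\begin{proof}
It suffices to show that $w$ is a viscosity solution, and by symmetry that it is a supersolution. If it is not, there are $x_0$, a quadratic polynomial $\phi$, and $\rho,\tau,\eta>0$ such that
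$$w(x_0)=\phi(x_0),\qquad w\ge\phi+2\tau\text{ on }\partial B_\rho(x_0),\qquad \tr(AD^2\phi)>p+\eta\text{ in }B_\rho(x_0).$$
Apply the ABP estimate to $w_j-\phi-\tau$ with $j$ large. Its lower contact set has measure at least some $c>0$ independent of $j$. Almost everywhere on this set we have $D^2w_j\ge D^2\phi$. Together with $\cM^-(D^2w_j)\le C$, this gives $\norm{D^2w_j}\le R$ for a fixed $R$. It also gives $\tr(AD^2w_j)>p+\eta$, contrary to the hypothesis.
\end{proof}

Let $H$ be as above, and let $v$ solve $H(x,D^2v)=0$. Suppose that $v$ is twice differentiable at $x_0$, with Hessian $M_0$. A \emph{smooth model} at $x_0$ is a $C^\infty$ map $G=(G_0,\dots,G_c)$, defined in a neighborhood $\mathcal N$ of $(x_0,M_0)$, such that
$$G(x_0,M_0)=0,\qquad \lambda I\le D_MG_0(x_0,M_0)\le\Lambda I,\qquad \abs H\le C\abs G\text{ in }\mathcal N.$$
Its \emph{defect set} $N$ consists of the points $x$ where $v$ is twice differentiable, $(x,D^2v(x))\in\mathcal N$, and $G(x,D^2v(x))\ne0$.

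\begin{proposition}\label{prop:density}
Let $G$ be a smooth model at $x_0$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $N$ has density zero at $x_0$, then for every $k\ge0$ there is $q\in\cP_{k+2}$ with
$$v-q=O(\abs{x-x_0}^{k+5/2}),\qquad H(x,D^2q)=O(\abs{x-x_0}^{k+1/2}).$$
\item If $\abs N=0$, then $v$ is $C^\infty$ near $x_0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $x_0=0$, $M_0=0$, and $v=o(\abs x^2)$. We work in balls $B_r=B_r(\bar x)$. In case (i) we take $\bar x=0$, and in case (ii) we allow any $\bar x$ near $0$. Put $s=k+1/2$, and for $q\in\cP_{k+2}$ let
$$e(q,r):=r^{-2}\norm{v-q}_{L^\infty(B_r)}+\norm{G(\cdot,D^2q)}_{L^\infty(B_r)}.$$

\noindent\textbf{Claim.} There are $\rho\in(0,1/2)$ and $C_0,\delta>0$ with the following property. Suppose that $0<r,e\le\delta$, $\abs{\bar x}\le\delta$, and $e(q,r)\le e$. Suppose also that, on $B_r$, we have $\norm{D^2q}\le\delta$ and $G(\cdot,D^2q)$ is within $\delta e$ of a polynomial map of degree at most $k$. Then some $q'\in\cP_{k+2}$ satisfies
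$$e(q',\rho r)\le\rho^se,\qquad \norm{q'-q}_{L^\infty(B_r)}\le C_0er^2.$$

The constants $\rho$ and $C_0$ are specified below. If no $\delta$ works, take counterexamples $(\bar x_j,r_j,e_j,q_j)$ with $\delta=1/j$. Write $x=\bar x_j+r_jy$ and set $w_j(y)=(v-q_j)(x)/(e_jr_j^2)$. Then $\abs{w_j}\le1$ for $\abs y<1$, and $w_j\in\mathcal S(C)$ because $\abs H\le C\abs G$. Along a subsequence, $w_j\to w$ locally uniformly and $G(x,D^2q_j)/e_j\to p(y)$ uniformly. Here $p$ is a polynomial map of degree at most $k$ with $\abs p\le1$.

Let $\mathcal L=D_MG(0,0)$ and fix $R$. If $\norm{D^2w_j(y)}\le R$ and $x\notin N$, then for large $j$
$$0=e_j^{-1}G\bigl(x,D^2q_j(x)+e_jD^2w_j(y)\bigr)=p(y)+\mathcal LD^2w_j(y)+o(1),$$
uniformly in $y$. The set of $y$ with $x\in N$ has measure tending to zero. For small $\tau$, each combination $\mathcal L_0+\tau\mathcal L_i$ is elliptic, so Lemma \ref{lem:stab} applies to it. Hence $w$ is smooth and $\mathcal LD^2w+p=0$.

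By the equation for the component $\mathcal L_0$, the derivatives of $w$ up to order $k+3$ are bounded in $\abs y\le1/2$ by a constant depending only on $n,k,\lambda,\Lambda$. Let $T$ be the Taylor polynomial of $w$ of degree $k+2$ at $0$. For a constant $C_0$ with the same dependence, $\abs T\le C_0$ in $\abs y\le1$ and $\abs{w-T}\le C_0\abs y^{k+3}$ in $\abs y\le1/2$. Moreover $\mathcal LD^2T+p=0$, since $p$ has degree at most $k$. For $q'=q_j+e_jr_j^2T(y)$ we obtain
$$e(q',\rho r_j)\le\bigl(C_0\rho^{k+1}+o(1)\bigr)e_j.$$
If $\rho$ is chosen with $C_0\rho^{k+1}\le\rho^s/2$, this is a contradiction. The Claim is proved.

We now iterate. Choose $\epsilon>0$ small. Then choose $r_0\le\epsilon^2$ so small that $e(0,r_0)\le\epsilon$ for all allowed centers with $\abs{\bar x}\le r_0$. Put $r_i=\rho^ir_0$, $e_i=\rho^{is}\epsilon$, and $q_0=0$. Suppose that $q_0,\dots,q_i$ have been produced by the Claim. Then $Q(y):=D^2q_i(\bar x+r_0y)$ has degree at most $k$, and its coefficients of degree $l$ are bounded by
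$$C\sum_{j<i}e_j\rho^{-jl}\le C\epsilon .$$
Every term in a derivative of order $k+1$ of $G(\bar x+r_0y,Q(y))$ contains either a factor $r_0$ or at least two derivatives of $Q$. So, on $B_{r_i}$, the map $G(\cdot,D^2q_i)$ is within $C\epsilon^2\rho^{i(k+1)}$ of its Taylor polynomial of degree $k$. For small $\epsilon$ this is at most $\delta e_i$, and the Claim produces $q_{i+1}$.

The $q_i$ converge to some $q\in\cP_{k+2}$, and $r_i^{-2}\abs{q-q_i}+\norm{D^2(q-q_i)}\le Ce_i$ on $B_{r_i}$. Hence $e(q,r_i)\le Ce_i$, which proves (i). In case (ii), take $k=0$. The constants do not depend on $\bar x$, so $v\in C^{2,1/2}$ near $0$. By continuity $G_0(x,D^2v)=0$ near $0$, and Schauder theory shows that $v$ is smooth there.
\end{proof}

We next construct smooth models. We use the basic properties of semialgebraic sets from \cite{BCR}. In particular, a set defined from semialgebraic sets by a first order formula is semialgebraic, by the Tarski--Seidenberg theorem.

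Let $\Omega\subset\R^m$ be open and semialgebraic. Let $F:\Sym(n)\times\Omega\to\R$ be continuous and semialgebraic, and let it satisfy \eqref{eq:UE} in $M$. By the stratification theorem \cite[Chapter 9]{BCR}, \cite[\S4]{DM}, its domain is a finite disjoint union of semialgebraic $C^\infty$ submanifolds, called \emph{strata}, with the following properties. On each stratum $S$, the function $F$ is smooth and the projection to $\R^m$ has constant rank. If $S'\ne S$ and $\dim S'\le\dim S$, then $S\cap\overline{S'}=\varnothing$.

\begin{lemma}\label{lem:model}
Let $(M_0,a_0)\in S$. Assume that $F$ is locally Lipschitz, or that the projection of $S$ has rank $m$. Then near $(M_0,a_0)$ there are a smooth function $\widetilde F$ and a smooth map $\Phi$ such that $\abs\Phi$ is comparable to $\dist(\cdot,S)$, and
$$\abs{F-\widetilde F}\le C\abs\Phi,\qquad \lambda I\le D_M\widetilde F(M_0,a_0)\le\Lambda I.$$
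If $S$ is not open, then some component of $\Phi$ has nonvanishing differential.
\end{lemma}

\begin{proof}
By the constant rank theorem, there is a smooth local retraction onto $S$ of the form $\pi(M,a)=(\pi_1(M,a),\pi_2(a))$, with $\pi_2(a)=a$ when the rank is $m$. Let $V$ be the tangent space at $M_0$ of the fiber of $S$ over $a_0$, and let $\ell$ be the differential of $F$ along this fiber. By \eqref{eq:UE}, $\ell\le\cM^+$ on $V$. The Hahn--Banach theorem extends $\ell$ to a functional $\tr(A\,\cdot)\le\cM^+$ on $\Sym(n)$, and then $\lambda I\le A\le\Lambda I$. Set
$$\Phi:=(M,a)-\pi(M,a),\qquad \widetilde F:=F\circ\pi+\tr\bigl(A(M-\pi_1)\bigr).$$
At $(M_0,a_0)$ the derivative $D_M\pi_1$ takes values in $V$, so $D_M\widetilde F=A$ there. The other assertions follow from the definition of $\Phi$.
\end{proof}

Suppose that $v$ solves $F(D^2v,a(x))=f(x)$ with $a,f$ smooth, and that $(D^2v(x_0),a(x_0))\in S$. Under the hypothesis of the lemma,
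\begin{equation}\label{eq:model}
 G(x,M):=\bigl(\widetilde F(M,a(x))-f(x),\ \Phi(M,a(x))\bigr)
\end{equation}
is a smooth model at $x_0$. Its defect set contains no point $x$ with $(D^2v(x),a(x))\in S$.

\begin{corollary}\label{cor:ae}
Let $\Omega\subset\R^n$ be open and semialgebraic. Let $H$ be continuous and semialgebraic on $\Omega\times\Sym(n)$, and let it satisfy \eqref{eq:UE} in $M$. If $H(x,D^2v)=0$ in $\Omega$, then the conclusion of Proposition \ref{prop:density}\textup{(i)} holds at almost every $x_0\in\Omega$.
\end{corollary}

\begin{proof}
Take $F(M,a)=H(a,M)$, $a(x)=x$, and $f=0$. Strata of rank less than $n$ project to null sets. So almost every $x_0$ belongs to, and is a density point of, the set $\{x\mid(D^2v(x),x)\in S\}$ for some stratum $S$ of rank $n$. Now use the model \eqref{eq:model}.
\end{proof}

\section{Proof of Theorem \ref{thm:exp}}\label{sec:exp}

We use the following theorem on Hausdorff limits \cite{Br,vdD}; see also \cite{LS}. Consider a semialgebraic family of nonempty compact subsets of a ball, each of dimension at most $d$. Then every Hausdorff limit of members of the family is semialgebraic and has dimension at most $d$.

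\begin{lemma}\label{lem:compact}
Let $B\subset\R^n$ be a ball. Let $H_j$ be continuous functions on $\overline B\times\Sym(n)$ which belong to one semialgebraic family, satisfy \eqref{eq:UE} in $M$, and satisfy $\abs{H_j(\cdot,0)}\le2$. Then there is a closed semialgebraic set $Z$ of dimension less than $n$ such that a subsequence converges locally uniformly on $(B\setminus Z)\times\Sym(n)$. The limit is continuous and semialgebraic, and satisfies \eqref{eq:UE}.
\end{lemma}

\begin{proof}
Let $D=\dim\Sym(n)$, and let $\Gamma_j$ be the graph of $H_j$. Map the ambient space onto a ball by $\zeta\mapsto\zeta/(1+\abs\zeta)$, take closures, and pass to a subsequence converging in the Hausdorff distance. Returning to the original space, we get a semialgebraic set $\Gamma$ with $\dim\Gamma\le n+D$. It contains all accumulation points of sequences $\zeta_j\in\Gamma_j$, and each of its points is the limit of such a sequence.

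Let $h^-(y,M)$ and $h^+(y,M)$ be the least and the greatest element of the fiber of $\Gamma$ over $(y,M)$. These functions are semialgebraic, and they are Lipschitz in $M$. By the intermediate value theorem applied to $H_j$, the fiber is the whole interval $[h^-,h^+]$. Hence $W:=\{h^-<h^+\}$ has dimension at most $n+D-1$. For each $y$, the fiber of $W$ over $y$ is open in $\Sym(n)$. So the projection of $W$ to $\overline B$ has dimension at most $n-1$. Let $Z$ be its closure.

If $y\notin Z$ and $(y_j,M_j)\to(y,M)$, then $H_j(y_j,M_j)\to h^+(y,M)$. This implies locally uniform convergence, and the lemma follows.
\end{proof}

By adding $f$ to the list $a$, we may assume that $f=0$. Fix $k$, and put
$$K:=2k,\qquad s:=k-3/2,\qquad\text{so that}\quad K-1-s=s+2.$$
For a dyadic cube $Q$ with side $\ell$ and center $x_Q$, let $B_Q:=B_{n\ell}(x_Q)$. Then $B_{Q'}\subset B_Q$ whenever $Q'\subset Q$, and $B_\ell(x)\subset B_Q$ for $x\in Q$. Define
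$$E(Q):=\ell^K+\inf_{P\in\cP_{K+2}}\Bigl\{\ell^{-2}\norm{u-P}_{L^\infty(B_Q)}+\norm{F(D^2P,a)}_{L^\infty(B_Q)}\Bigr\}.$$
Every subcube $Q'$ of side $2^{-i}\ell$ satisfies
\begin{equation}\label{eq:trivial}
 E(Q')\le4^iE(Q).
\end{equation}

\begin{lemma}\label{lem:step}
There is an integer $m_0$, depending only on $F$ and $K$, with the following property. Given $u$, $a$, and a compact subset of $B_1$, every sufficiently small dyadic cube $Q$ in that subset admits an integer $1\le i\le m_0$ such that
$$E(Q')\le2^{-i(K-1)}E(Q)$$
for at least nine tenths of its subcubes $Q'$ of side $2^{-i}\ell$.
\end{lemma}

\begin{proof}
Suppose not. Then for each $j$ there are $u$, $a$, and a compact set containing arbitrarily small cubes $Q$ for which no $i\le j$ works. Let $Q$ be such a cube and let $e=E(Q)$. Choose $P\in\cP_{K+2}$ for which the expression in braces is at most $e$. Let $\hat a$ be the Taylor polynomial of $a$ of degree $K+2$ at $x_Q$. For $x=x_Q+\ell y$ with $\abs y\le n$, set
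\begin{gather*}
 v_j(y):=\frac{(u-P)(x)}{e\ell^2},\\
 \widetilde H_j(y,M):=\frac{F(D^2P(x)+eM,a(x))}{e},\qquad
 H_j(y,M):=\frac{F(D^2P(x)+eM,\hat a(x))}{e}.
\end{gather*}
Then $\abs{v_j}\le1$, $\widetilde H_j(y,D^2v_j)=0$, and $\abs{\widetilde H_j(\cdot,0)}\le1$.

Testing the infimum with the zero polynomial gives $\ell^K\le e\le C\ell^{-2}$. Hence $\abs P\le C$ and $\norm{D^2P}\le C\ell^{-2}$ on $B_Q$. Since $\abs{a-\hat a}\le C\ell^{K+3}$, condition \eqref{eq:Lip} yields
$$\abs{\widetilde H_j-H_j}\le C\ell(1+\norm M).$$
Here $C$ may depend on $u$, $a$, and the compact set, but not on $Q$. We choose $Q$ so small that $C\ell\le1/j$.

The $H_j$ belong to one semialgebraic family. Its parameters are $e$ and the coefficients of $D^2P$ and $\hat a$ as polynomials in $y$; no bound on these is needed. By Lemma \ref{lem:compact} and equicontinuity, we may assume that $v_j\to v$ locally uniformly in $B_n$, and that $\widetilde H_j\to H$ locally uniformly on $(B_n\setminus Z)\times\Sym(n)$. By stability, $H(y,D^2v)=0$ in $B_n\setminus Z$.

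Call a dyadic subcube $Q'$ of $[-\frac12,\frac12)^n$, of side $2^{-i}$, \emph{good} if $\overline{B_{Q'}}\subset B_n\setminus Z$ and some $q\in\cP_{K+2}$ satisfies
$$4^i\norm{v-q}_{L^\infty(B_{Q'})}+\norm{H(\cdot,D^2q)}_{L^\infty(B_{Q'})}\le2^{-iK}.$$
Apply Corollary \ref{cor:ae} with $K$ in place of $k$. It shows that, for almost every point, all sufficiently small cubes containing that point are good. Hence we may fix $i\ge2$ such that at least nine tenths of the cubes of side $2^{-i}$ are good.

For each of these finitely many cubes, use $P+e\ell^2q(y)$ as a competitor on the corresponding subcube of $Q$. For large $j$, the value of $E$ on that subcube is at most
$$(2^{-i}\ell)^K+2\cdot2^{-iK}e\le3\cdot2^{-iK}e\le2^{-i(K-1)}e.$$
Once $j\ge i$, this contradicts the choice of $Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exp}]
Put $\varepsilon_k:=1/(2m_0)$ and $\kappa:=1/(m_0(s+2))$. For a cube $Q$ of side $\ell$, define
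$$W(Q):=\ell^{\,n-\varepsilon_k}\bigl(\ell^{-s}E(Q)\bigr)^\kappa.$$
Subdivide $Q$ as in Lemma \ref{lem:step}, and let $t=2^{i/m_0}\in(1,2]$. On nine tenths of the subcubes, the quantity $\ell^{-s}E$ is multiplied by at most $2^{-i(s+2)}$. On the others, by \eqref{eq:trivial}, it is multiplied by at most $2^{i(s+2)}$. Therefore
\begin{equation}\label{eq:super}
 \sum_{Q'}W(Q')\le\Bigl(\frac9{10}t^{-1/2}+\frac1{10}t^{3/2}\Bigr)W(Q)\le W(Q).
\end{equation}
The last inequality holds because the factor is convex in $t$ and is at most $1$ at $t=1$ and at $t=2$.

The ball $B_1$ is a countable union of dyadic cubes $Q_0$ such that Lemma \ref{lem:step} applies to $Q_0$ and all its subcubes. It suffices to treat one of them. Given a large integer $p$, subdivide repeatedly, and stop as soon as the side is at most $2^{-p}$. This gives a partition of $Q_0$ into cubes with sides in $(2^{-p-m_0},2^{-p}]$. By \eqref{eq:super}, the sum of $W$ over this partition is at most $W(Q_0)$.

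Let $N_p$ be the union of the cubes in the partition with $E(Q)>\ell^s$. For $d>n-\varepsilon_k$, the sides of these cubes satisfy
$$\sum\ell^d\le2^{-p(d-n+\varepsilon_k)}W(Q_0).$$
This is summable in $p$. Hence $\limsup_pN_p$ has Hausdorff dimension at most $n-\varepsilon_k$.

Let $x\in Q_0$ lie outside this set, and put $r_p=2^{-p-m_0}$. For all large $p$ there is $P_p\in\cP_{K+2}$ with
$$r_p^{-2}\abs{u-P_p}+\abs{F(D^2P_p,a)}\le Cr_p^s\quad\text{in }B_{r_p}(x).$$
It follows that $\abs{D^j(P_{p+1}-P_p)(x)}\le Cr_p^{k+1/2-j}$ for every $j$. For $j\le k$, the derivatives $D^jP_p(x)$ therefore converge, and their limits define $P_x\in\cP_k$. For $j>k$, they are $O(r_p^{k+1/2-j})$. Thus
$$r_p^{-2}\abs{P_x-P_p}+\norm{D^2(P_x-P_p)}=O(r_p^s)\quad\text{in }B_{r_p}(x),$$
and \eqref{eq:exp} follows.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

We begin with a lemma on zeros of finite order.

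\begin{lemma}\label{lem:zeros}
Let $u$, $\Sigma_k$, and $P_x$ be as in Theorem \ref{thm:exp}, and let $\psi(M,y)$ be smooth on an open set. Consider the points $x\notin\Sigma_k$ at which the function $y\mapsto\psi(D^2P_x(y),y)$ is defined and vanishes, while one of its derivatives of order at most $k-2$ does not vanish. These points lie in a countable union of $C^1$ hypersurfaces.
\end{lemma}

\begin{proof}
The set $B_1\setminus\Sigma_k$ is the union of the sets $X_j$ of those $x$ for which $\abs x\le1-1/j$, the coefficients of $P_x$ are bounded by $j$, and $\abs{u-P_x}\le j\abs{\cdot-x}^{k+1/2}$ in $B_{1/j}(x)$. For $x,x'\in X_j$ we have
$$\abs{D^\alpha(P_x-P_{x'})(x)}\le C_j\abs{x-x'}^{k+1/2-\abs\alpha},\qquad\abs\alpha\le k.$$
By Whitney's extension theorem \cite[Chapter VI]{St}, there is $u_j\in C^k(\R^n)$ whose Taylor polynomial at each $x\in X_j$ is $P_x$. The function $h(y)=\psi(D^2u_j(y),y)$ is $C^{k-2}$ on its open domain. If $x\in X_j$ is as in the statement, then $D^\alpha h(x)=0\ne\nabla D^\alpha h(x)$ for some $\abs\alpha\le k-3$. The set $\{D^\alpha h=0,\ \nabla D^\alpha h\ne0\}$ is a $C^1$ hypersurface.
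\end{proof}

Fix a stratification for the tame operator $F$, and put $l=3n$. The proof has four steps.

\medskip
\noindent\textbf{Step 1. The singular set is nowhere dense.}
Let $B\subset B_1$ be a ball. Consider the strata $S$ for which $\{x\in B\mid(D^2u(x),a(x))\in S\}$ has positive measure. Choose one of largest dimension, and choose $x_0$ in the corresponding set. A neighborhood of $(D^2u(x_0),a(x_0))$ misses all other strata of dimension at most $\dim S$. So, after shrinking its domain, the model \eqref{eq:model} has a defect set of measure zero. By Proposition \ref{prop:density}(ii), $u$ is smooth near $x_0$. This proves (i).

The same proposition shows that $u$ is smooth near any point $x$ at which $u$ is twice differentiable and $(D^2u(x),a(x))$ lies in an open stratum.

\medskip
\noindent\textbf{Step 2. Construction of $\mathcal R$.}
Let $S$ be a stratum which is not open. Let $\mathcal J_S$ be the set of $(b,g)\in\cP_l^m\times\cP_l$ for which some $P\in\cP_{l+2}$ satisfies $(D^2P(0),b(0))\in S$ and
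$$\dist\bigl((D^2P(y),b(y)),S\bigr)+\abs{F(D^2P(y),b(y))-g(y)}=O(\abs y^{l+1})\quad\text{as }y\to0.$$
This set is semialgebraic. We show that it has measure zero.

Cover $S$ by countably many neighborhoods from Lemma \ref{lem:model}. In each of them, fix a component $\phi$ of $\Phi$ with $d\phi\ne0$. Let $T_l$ denote the Taylor polynomial of degree $l$ at $0$. If $(D^2P(0),b(0))$ lies in this neighborhood, the condition above implies
$$T_l\bigl[\phi(D^2P,b)\bigr]=0,\qquad g=T_l\bigl[\widetilde F(D^2P,b)\bigr].$$
The map $(P,b)\mapsto T_l[\phi(D^2P,b)]\in\cP_l$ is a submersion. Indeed, its differential has the form
$$(\dot P,\dot b)\mapsto T_l\bigl[\tr(A(y)D^2\dot P)+\beta(y)\cdot\dot b\bigr],\qquad(A(0),\beta(0))\ne0.$$
If $A(0)\ne0$, then $\tr(A(0)D^2\cdot)$ maps the homogeneous polynomials of degree $j+2$ onto those of degree $j$. If $\beta(0)\ne0$, we can use $\dot b$ instead. In both cases we can solve degree by degree.

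Hence $\mathcal J_S$ is covered by countably many smooth images of manifolds of dimension $\dim\cP_{l+2}+(m-1)\dim\cP_l$. This is less than $(m+1)\dim\cP_l$, because
$$\frac{\dim\cP_{l+2}}{\dim\cP_l}=\frac{(n+l+1)(n+l+2)}{(l+1)(l+2)}<\Bigl(\frac43\Bigr)^2<2.$$
So $\mathcal J_S$ has measure zero. A semialgebraic null set lies in the zero set of a nonzero polynomial. We choose a nonzero polynomial $\mathcal R$ vanishing on all the sets $\mathcal J_S$.

\medskip
\noindent\textbf{Step 3. The dimension bound.}
Apply Theorem \ref{thm:exp} with $k=l+3$. Let $x\in\Sing_\infty(u)$ lie outside $\Sigma_k\cup\Res(a,f)$. By Step 1, the point $(D^2P_x(x),a(x))$ lies in a stratum $S$ which is not open. Take $\Phi$ from one of the countably many neighborhoods of Step 2.

Suppose that $\Phi(D^2P_x(y),a(y))=O(\abs{y-x}^{l+1})$. Truncate $P_x$ at degree $l+2$ and $(a,f)$ at degree $l$. The second estimate in \eqref{eq:exp} then shows that $j_x(a,f)\in\mathcal J_S$. This is impossible, since $x\notin\Res(a,f)$.

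So some component of $\Phi(D^2P_x,a)$ vanishes at $x$ and has a nonzero derivative of order at most $l$ there. By Lemma \ref{lem:zeros}, all such $x$ lie in countably many $C^1$ hypersurfaces. This proves (ii), with $\varepsilon=\varepsilon_{l+3}\le1$.

\medskip
\noindent\textbf{Step 4. Generic data.}
The set $\{\mathcal R=0\}$ is a finite union of submanifolds of positive codimension. The map $(x,p)\mapsto j_x((a,f)+p)$ is a submersion. By Sard's theorem, for almost every $p$ the map $x\mapsto j_x((a,f)+p)$ is transversal to each of these submanifolds. Then the resonant set is a finite union of submanifolds of dimension at most $n-1$. This proves (iii), and completes the proof of Theorem \ref{thm:main}.

\begin{proof}[Proof of Corollary \ref{cor:Isaacs}]
Apply Theorem \ref{thm:exp} with $k=5$, and Lemma \ref{lem:zeros} with $\psi=\tr(A_iM)-f_i(y)$. Discard $\Sigma_5$, the resulting hypersurfaces, and the set where \eqref{eq:nonres} fails. At a remaining point $x$, the equation gives at least one $i$ with $L_iP_x(x)=f_i(x)$. For each such $i$, the function $L_iP_x-f_i$ vanishes at $x$ together with its derivatives up to order three. If two indices $i\ne j$ had this property, then
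$$L_jf_i(x)=L_jL_iP_x(x)=L_if_j(x),$$
contrary to \eqref{eq:nonres}.

So the index $i$ is unique, and near $(x,D^2P_x(x))$ the operator equals $\tr(A_iM)-f_i$. This is a smooth model with empty defect set. By Proposition \ref{prop:density}(ii), $u$ is smooth near $x$, and $i$ remains the only active index nearby.
\end{proof}

\section{Proof of Theorem \ref{thm:example}}\label{sec:example}

As in \cite{NV,NTV,Chu}, we first build a function, then show that differences of its Hessians are uniformly indefinite, and finally define the operator. The singularity is supplied by $w(\xi)=P_5(\xi)/\abs\xi$, where $P_5$ is Cartan's isoparametric cubic on $\R^5$. This function is semialgebraic, $2$-homogeneous, smooth away from $0$, and belongs to $C^{1,1}\setminus C^2$. By \cite[Proposition 2.1]{Chu} with $s=t=0$,
\begin{equation}\label{eq:NTV}
 \lambda_1\bigl(D^2w(\xi)-D^2w(\xi')\bigr)\ge\tfrac1{44}\norm{D^2w(\xi)-D^2w(\xi')}\quad\text{for }\xi,\xi'\ne0.
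\end{equation}

The construction has four parameters, fixed in this order: a small $\eta>0$, a large integer $N\ge\max\{40,1/\eta\}$ divisible by $20$, a large integer $L$, and a small $\mu>0$. We put $\omega:=NL^2$. In this section $C$ and $c$ are absolute constants, and subscripts indicate dependence on the parameters.

\medskip
\noindent\textbf{Step 1. A function supported in a slab.}
Write $x=(z,t,y,\xi)\in\R\times\R\times\R^d\times\R^5$. The variable $y=(y_{g,a})$ is indexed by $g\in\Z/20\Z$ and $0\le a\le750$, so $d=15020$ and $n=d+7$. We call $g$ the \emph{group}.

Form a graph on $\{0,\dots,750\}$ as follows. Join each $a\ge1$ to $0$. Split $\{1,\dots,750\}$ into three copies of $\Z/250\Z$, and add the $250^2$ triangles $\Delta=(i,j,i+j)$, with one vertex in each copy. These triangles have no edge in common.

For $\abs z<1$, let
$$E:=\bigl(e^t(1-z^2)\bigr)^{\sqrt2\,\omega},\qquad
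\kappa:=\frac{1+z^2}{1-z^2},\qquad
\nu:=\frac{-2z\,e_z+(1-z^2)\,e_t}{1+z^2}.$$
Then $\abs\nu=1$ and $\nabla E=\sqrt2\,\omega\kappa E\,\nu$.

Let $\varphi=(1+\sqrt5)/2$. For $j=hN+r$ with $h\in\Z$ and $0\le r<N$, define
$$\kappa_j:=\frac{(N-r)\varphi^h+r\varphi^{h+1}}N,\qquad
\rho_j:=\frac\kappa{\kappa_j},\qquad \tau_j:=N(\rho_j-1).$$
We have $0.38/N\le\kappa_{j+1}/\kappa_j-1\le1/N$. Hence, for any $\kappa>0$, some $\tau_j$ lies in $[0,1]$. Moreover, the indices with $\abs{\tau_j}\le3$ form a set of fewer than $20$ consecutive integers. We assign $j$ to the group $j\bmod20$, and call $j$ \emph{active} if $\abs{\tau_j}\le2$.

Define the slow and fast phases by
\begin{equation}\label{eq:phases}
 \vartheta_h:=L\varphi^hy,\qquad
 \theta^j:=L\bigl((N-r)\vartheta_h+r\vartheta_{h+1}\bigr)=\omega\kappa_jy.
\end{equation}
Since $\varphi^2=\varphi+1$, we have
\begin{equation}\label{eq:Fib}
 \vartheta_{h+2}=\vartheta_{h+1}+\vartheta_h.
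\end{equation}
If $g$ is the group of $j$, put $\theta^j_{ab}:=\theta^j_{g,a}-\theta^j_{g,b}$ and $e^j_{ab}:=e_{g,a}-e_{g,b}$.

Fix a piecewise polynomial $C^3$ embedding $\gamma:\R/\Z\to\R^2$, and form the list
$$T^j:=\bigl(z,\ \tau_j,\ r/N,\ \gamma(\xi_1),\dots,\gamma(\xi_5),\ \cos\vartheta_h,\ \sin\vartheta_h,\ \cos\vartheta_{h+1},\ \sin\vartheta_{h+1}\bigr).$$
Here $\cos$ and $\sin$ act componentwise. The list has $13+4d<250^2$ entries. We pad it with zeros and index it by the triangles. Set $c^j_{a0}:=1$, and $c^j_{ab}:=\eta T^j_\Delta$ if $ab$ is an edge of $\Delta$.

Let $\phi$ be a piecewise polynomial $C^3$ function supported in $[-2,2]$, with $0\le\phi\le1$ and $\phi=1$ on $[0,1]$. Let $\chi$ be a piecewise polynomial $C^3$ function supported in $(-\frac12,\frac12)^5$, with $\chi\ge0$ and $\chi=1$ near $0$. Let $W$ be the $\Z^5$-periodic extension of $\chi w$. For $\abs z<1$, define $U:=U_0+U_1$, where
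$$U_0:=\sum_{j\in\Z}\frac{E\,\phi(\tau_j)}{(\omega\kappa_j)^2}\sum_{ab}c^j_{ab}\cos\theta^j_{ab},\qquad
U_1:=\mu E(1-z^2)^2W(\xi).$$
The inner sum runs over the edges of the graph. For $\abs z\ge1$, set $U:=0$.

\medskip
\noindent\textbf{Step 2. The Hessian of $U$.}
Differentiating only the factors $E$ and $\cos\theta^j_{ab}$, and keeping $\kappa\nu$ frozen, gives the main term
$$\mathbf M:=E\sum_j\phi(\tau_j)\sum_{ab}c^j_{ab}\Bigl[\cos\theta^j_{ab}\bigl(2\rho_j^2\,\nu\otimes\nu-e^j_{ab}\otimes e^j_{ab}\bigr)-\sqrt2\rho_j\sin\theta^j_{ab}\bigl(\nu\otimes e^j_{ab}+e^j_{ab}\otimes\nu\bigr)\Bigr].$$
Write $D^2U_0=\mathbf M+\mathbf R$. To describe $\mathbf R$, use the derivatives $\tilde\partial=(\omega\kappa_j)^{-1}\partial$. They satisfy
$$\tilde\partial_zz=\tilde\partial_{\xi_i}\xi_i=\frac{\rho_j}\omega\,\frac{1-z^2}{1+z^2},\qquad
\tilde\partial_z\rho_j=\frac{\rho_j^2}\omega\,\frac{4z}{(1+z^2)^2},\qquad
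\tilde\partial_y\vartheta_h=\frac L\omega\,\frac{\varphi^h}{\kappa_j}\,I.$$
The number $\varphi^h/\kappa_j$ depends only on $r$. Thus $\mathbf R$ is a sum, over the active $j$, of boundedly many terms
\begin{equation}\label{eq:terms}
 E\,\phi^{(i)}(\tau_j)\cos\theta^j_{ab}\;\Psi\quad\text{or}\quad E\,\phi^{(i)}(\tau_j)\sin\theta^j_{ab}\;\Psi,\qquad i\in\{0,1,2\}.
\end{equation}
Each $\Psi$ is a matrix valued function of $(z,\tau_j,\xi,e^{\ii\vartheta_h},e^{\ii\vartheta_{h+1}})$, defined for $\abs z\le1$ and $\abs{\tau_j}\le3$. It is semialgebraic for $\xi$ in a period cell, and it depends on $j$ only through $r$. Its supremum and its Lipschitz constant are at most
\begin{equation}\label{eq:sizes}
 C_NL/\omega\le C_N/L\quad\text{if }i=0,\qquad C_N/\omega\le C_N/L^2\quad\text{if }i\ge1.
\end{equation}
For $\xi\in[-\frac12,\frac12]^5\setminus\{0\}$ we also have
$$D^2U_1=\mathbf N:=\mu E\bigl[(1-z^2)^2\chi(\xi)D^2w(\xi)+\Gamma(z,\xi)\bigr].$$
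Here $D^2w$ occupies the $\xi$ block. The function $\Gamma$ is semialgebraic, independent of $\mu$, and Lipschitz on $[-1,1]\times(\R/\Z)^5$.

These formulas show that $U$, $DU$, and $D^2U$ are bounded by a constant times $E$. Hence $U\in C^{1,1}_{\rm loc}(\R^n)$. Since $U_0\in C^3$ for $\abs z<1$, the function $U$ fails to be $C^2$ near every point with $\abs z<1$ and $\xi\in\Z^5$.

We now treat the variables in these formulas as independent. A \emph{state} is a tuple
$$X=\bigl(E,z,\xi,\kappa,(\vartheta_h)_{h\in\Z}\bigr).$$
Here $E\ge0$, $\abs z\le1$, $\xi\in(\R/\Z)^5\setminus\{0\}$, and $\kappa>0$ are arbitrary, and the $\vartheta_h\in(\R/2\pi\Z)^d$ are subject only to \eqref{eq:Fib}. We define $\nu$ from $z$, then $\rho_j$ and $\tau_j$ from $\kappa$, and $\theta^j$ by the first formula for it in \eqref{eq:phases}. In this way $\mathbf M$, $\mathbf R$, and $\mathbf N$ are defined for every state.

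The three matrices are unchanged by the \emph{shift} $(\kappa,(\vartheta_h))\mapsto(\varphi\kappa,(\vartheta_{h-1}))$, which sends $j$ to $j+N$. So all their values are attained with $1\le\kappa\le\varphi$, where only finitely many $j$ matter. By \eqref{eq:Fib}, all the sines and cosines involved are polynomials in those of $\vartheta_0$ and $\vartheta_1$. Therefore
$$\cH:=\overline{\{(\mathbf M+\mathbf R+\mathbf N)(X)\mid X\text{ is a state}\}}$$
is a closed semialgebraic cone. It contains $0$, and it contains $D^2U(x)$ for almost every $x$.

\medskip
\noindent\textbf{Step 3. Differences of Hessians.}
Fix two states $X$ and $X'$. We use primes for quantities at $X'$, and $\delta$ for differences. Put $D:=\norm{\delta\mathbf M}$. Let $\sigma=1$ if $\nu\cdot\nu'\ge0$, and $\sigma=-1$ otherwise.

Fix a group. At $X$ it has at most one active index $j$. Put $A=E\phi(\tau_j)$, and write $T,\theta,\rho$ for $T^j,\theta^j,\rho_j$. Define $A',T',\theta',\rho'$ in the same way, using the active index of this group at $X'$. If the group has no active index at one of the states, we set the amplitude there to zero and copy the other data from the other state.

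\medskip
\noindent\textbf{Claim 1.} If $\eta$ is a sufficiently small absolute constant, then for each group
$$\alpha:=\sum_{a\ge1}\bigl|Ae^{\ii\theta_{a0}}-A'e^{\ii\sigma\theta'_{a0}}\bigr|\le CD,\qquad \beta:=\abs{AT-A'T'}\le CD.$$
Moreover $\abs{\tr\delta\mathbf M}\le CD/N$.

\begin{proof}[Proof of Claim 1]
Note that $\theta_{ab}=\theta_{a0}-\theta_{b0}$ and $\abs T\le C$. Hence
\begin{equation}\label{eq:elem}
\begin{gathered}
 \abs{A-A'}+\max\{A,A'\}\bigl|e^{\ii\theta_{ab}}-e^{\ii\sigma\theta'_{ab}}\bigr|\le C\alpha,\\
 \max\{A,A'\}\abs{T-T'}\le C(\alpha+\beta).
\end{gathered}
\end{equation}
Within the group, the entry $(a,0)$ of $\mathbf M$ is $A\cos\theta_{a0}$. For an edge $ab$ of a triangle $\Delta$, the entry $(a,b)$ is $\eta AT_\Delta\cos\theta_{ab}$. For $a\ge1$, the $(z,t)$ part of row $a$ is $-\sqrt2S_a\nu$, where
$$S_a:=\rho A\Bigl(\sin\theta_{a0}+\eta\sum_bT_{\Delta(ab)}\sin\theta_{ab}\Bigr).$$
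Here $b\ge1$ runs over the neighbors of $a$, and $\Delta(ab)$ is the triangle containing $ab$.

Since $\nu$ and $\nu'$ are unit vectors with $\sigma\nu\cdot\nu'\ge0$, we have
$$\abs{S_a-\sigma S_a'}\le\sqrt2\,\abs{S_a\nu-S_a'\nu'}\le D.$$
Now $\rho=1+\tau/N$, where $\tau$ is an entry of $T$ and $1/N\le\eta$. Using \eqref{eq:elem} and the entries $(a,0)$, we obtain
$$\alpha\le CD+C\eta(\alpha+\beta).$$

The three phases around a triangle add up to zero. So they cannot all lie at distance less than $\pi/6$ from odd multiples of $\pi/2$. Hence each triangle has an edge with $\abs{\cos\theta_{ab}}\ge1/2$. The corresponding entries of $\mathbf M$, together with \eqref{eq:elem}, give
$$\eta\beta\le CD+C\eta\alpha.$$
For small $\eta$, the last two inequalities imply $\alpha+\eta\beta\le CD$. We now fix $\eta$, and the first assertion follows.

The group contributes $2(\rho^2-1)A\sum_{ab}c_{ab}\cos\theta_{ab}$ to $\tr\mathbf M$. Since $\rho^2-1=(2\tau+\tau^2/N)/N$, the bound on the trace follows from \eqref{eq:elem}.
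\end{proof}

We fix $N$ so large that $\abs{\tr\delta\mathbf M}\le D/2$. The positive eigenvalues of $\delta\mathbf M$ then add up to at least $D/4$, so
\begin{equation}\label{eq:lamM}
 \lambda_1(\delta\mathbf M)\ge D/(4n).
\end{equation}

\noindent\textbf{Claim 2.} We have $\norm{\delta\mathbf R}\le C_ND/L$, and
$$\abs{\delta E}+\max\{E,E'\}\bigl(\abs{\delta z}+\dist(\xi,\xi')\bigr)\le C_ND.$$

\begin{proof}[Proof of Claim 2]
By symmetry and homogeneity, we may assume that $E=1\ge E'$. If $D\ge c/N$, both assertions follow from \eqref{eq:sizes} and the boundedness of the variables. So suppose that $D<c/N$, with $c$ small.

Choose $j=hN+r$ with $\tau_j\in[0,1]$, and apply Claim 1 to its group. Since $A=1$, we get $\abs{A'-1}+\abs{T-T'}\le CD$. In particular, this group has an active index $j'=h'N+r'$ at $X'$. The entry $r/N$ of $T$ shows that $r'=r$. After applying a power of the shift to $X'$, we may assume that $j'=j$. The other entries of $T$ show that $z$, $\tau_j$, $\xi$, $\vartheta_h$, and $\vartheta_{h+1}$ differ by at most $CD$ at the two states. It follows that $\sigma=1$ and $\abs{\delta E}\le CD$. This proves the second assertion.

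Let $k$ be any index active at $X$ or at $X'$. Then $\abs{k-j}<20$ and $\abs{\delta\tau_k}\le CD\le1$. So $k$ is the only index of its group which can be active at either state. By \eqref{eq:Fib}, all the arguments of the functions $\Psi$ belonging to $k$ differ by at most $CD$. By \eqref{eq:phases}, the fast phases $\theta^k$ differ by at most $CNLD$. In view of \eqref{eq:sizes}, the terms \eqref{eq:terms} with $i\ge1$ therefore change by at most $C_ND/L$.

For the terms with $i=0$ we use Claim 1 instead. It gives $\abs{\delta(E\phi(\tau_k)e^{\ii\theta^k_{ab}})}\le CD$. By \eqref{eq:sizes}, these terms also change by at most $C_ND/L$.
\end{proof}

By Claim 2, $\delta\mathbf N$ differs by at most $\mu C_{N,L}D$ from
$$Y:=\mu E(1-z^2)^2\chi(\xi)\bigl(D^2w(\xi)-D^2w(\xi')\bigr).$$
Fix $L$ large, and then $\mu$ small, so that
$$\norm{\delta\mathbf R}+\norm{\delta\mathbf N-Y}\le D/(16n).$$
The matrix $Y$ is supported in the $\xi$ block, and $\delta\mathbf M$ is supported in the complementary block. By \eqref{eq:NTV} and \eqref{eq:lamM},
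$$\lambda_1\bigl(\delta(\mathbf M+\mathbf R+\mathbf N)\bigr)\ge\frac{D+\norm Y}{8n}-\frac D{16n}\ge\frac{D+\norm Y}{16n}.$$
The norm of the same matrix is at most $2(D+\norm Y)$. Passing to the closure, and putting $\theta_0:=1/(32n)$, we conclude that
\begin{equation}\label{eq:hyp}
 \lambda_1(M-M')\ge\theta_0\norm{M-M'}\quad\text{for all }M,M'\in\cH.
\end{equation}

\medskip
\noindent\textbf{Step 4. The operator and the solutions.}
We use the formula of \cite[Lemma 3.1]{Chu}:
$$F(M):=\inf_{M'\in\cH}\bigl\{\tr(M-M')+\sqrt n\,\theta_0^{-1}\lambda_1(M-M')\bigr\}.$$
Each function in the infimum satisfies \eqref{eq:UE} with $\lambda=1$ and $\Lambda=1+\sqrt n/\theta_0$. By \eqref{eq:hyp}, each is nonnegative on $\cH$. Thus $F$ is finite, satisfies \eqref{eq:UE}, and vanishes on $\cH$. Since $\cH$ is a semialgebraic cone, $F$ is semialgebraic and positively $1$-homogeneous.

Let $K\subset(-1,1)$ be compact and nowhere dense. Choose pairwise disjoint intervals $[z_j-r_j,z_j+r_j]\subset(-1,1)\setminus K$ such that $r_j\to0$ and every point of $K$ is an accumulation point of $(z_j)$. Define
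$$u(x):=\sum_j\alpha_j\,U\bigl((x-z_je_z)/r_j\bigr),$$
with $\alpha_j>0$ so small that the series converges in $C^{1,1}(B_1)$. The summands have disjoint supports, so $D^2u\in\cH$ almost everywhere. A $C^{1,1}$ function which solves the equation almost everywhere is a viscosity solution \cite[\S2]{CCKS}. Hence $F(D^2u)=0$ in $B_1$.

By Step 2, $\Sing(u)$ contains every point of $B_1$ with $z=z_j$ and $\xi\in r_j\Z^5$. It is relatively closed, so it contains $(K\times\R^{n-1})\cap B_1$. Theorem \ref{thm:example} is proved.

\begin{corollary}\label{cor:iso}
In some dimension there is a semialgebraic uniformly elliptic operator, depending only on the eigenvalues of the Hessian, which has a $C^{1,1}$ viscosity solution with a singular set of positive measure.
\end{corollary}

\begin{proof}
Let $v_1,\dots,v_{n'}$ be a $\theta_0/4$-net of the unit sphere of $\R^n$. Define $\Pi:\R^{n'}\to\R^n$ by $\Pi e_i=v_i/\sqrt{n'}$. This map is onto and sends $B_1$ into $B_1$. For small $M\in\Sym(n)$, the increasingly ordered eigenvalues $\zeta_i(M)$ of $\operatorname{diag}(1,\dots,n')+\Pi^TM\Pi$ are smooth in $M$, and $d\zeta_i(0)M=v_i^TMv_i/n'$. By \eqref{eq:hyp}, there are $c_1,\epsilon>0$ such that
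$$\max_i\bigl(\zeta_i(M)-\zeta_i(M')\bigr)\ge c_1\abs{\zeta(M)-\zeta(M')}\quad\text{for }M,M'\in\cH_\epsilon:=\cH\cap\{\norm\cdot\le\epsilon\}.$$
Put $g(p)=\sum_ip_i+\sqrt{n'}c_1^{-1}\max_ip_i$. For $A\in\Sym(n')$ with increasingly ordered eigenvalue vector $\lambda(A)$, define
$$F'(A):=\min_{M\in\cH_\epsilon}g\bigl(\lambda(A)-\zeta(M)\bigr).$$
This operator is semialgebraic, and it vanishes when $\lambda(A)\in\zeta(\cH_\epsilon)$. It is uniformly elliptic because the ordered eigenvalues are monotone in $A$.

Take $u$ from Theorem \ref{thm:example}, where $K$ has positive measure in every neighborhood of $0$. Multiply $u$ by a small positive constant so that $\norm{D^2u}\le\epsilon$. Then $\frac12\sum_ii\,x_i^2+u(\Pi x)$ is $C^{1,1}$ and solves $F'=0$ almost everywhere. Its singular set is $B_1\cap\Pi^{-1}(\Sing(u))$, which has positive measure.
\end{proof}

\end{document}
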